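\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\cB}{\mathcal{B}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{\textbf{Dense Infinite $B_2[g]$ Sequences via Multiscale Composition}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A set $A$ of positive integers is a $B_2[g]$ sequence if every integer has at most $g$ representations $a+a'$ with $a\le a'$ in $A$. Such a set has $O(\sqrt{gX})$ elements up to $X$. Erd\H{o}s and R\'enyi (1960) showed that a random sequence has $X^{1/2-\eps}$ elements up to every large $X$ with $g=O(1/\eps)$. To our knowledge, later work improved only the constant factor in this trade-off.

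We construct such sequences with $g=(1/\eps)^{O(1/\log\log(1/\eps))}$. Equivalently, we raise the density exponent from $1/2-\Theta(1/g)$ to $1/2-g^{-\Omega(\log\log g)}$. Membership of $n$ can be decided in time polynomial in $\log n$. The construction adapts the composition of linear maps with local gadgets that Brakensiek et al.\ (2026) used to build subspace evasive sets. Our gadgets are parabolas over finite fields of very different sizes.
\end{abstract}

\section{Introduction}

This paper is about how dense an infinite set of integers can be if no sum is repeated many times. For a set $A$ of positive integers, write $A(X)=|A\cap[1,X]|$. We call $A$ a \emph{$B_2[g]$ sequence} if, for every $n$, the equation $n=a+a'$ has at most $g$ solutions with $a\le a'$ in $A$. The $B_2[1]$ sequences are the Sidon sequences. Counting sums gives $A(X)=O(\sqrt{gX})$.

For a single value of $X$, algebraic constructions attain this order of magnitude~\cite{ET41}. It is much harder to find one set that is dense at every large $X$. Erd\H{o}s conjectured that, for every $\eps>0$, some Sidon sequence satisfies $A(X)\ge X^{1/2-\eps}$ for all large $X$. The greedy algorithm gives the exponent $1/3$, and Ruzsa~\cite{Ruz98} reached $\sqrt2-1$.

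Erd\H{o}s and R\'enyi~\cite{ER60} proved that the exponent $1/2-\eps$ is attainable if $g$ may depend on $\eps$. Their random sequences have exponent arbitrarily close to $1/2-1/(2g+2)$. Cilleruelo improved this to $1/2-1/(4g+2)$, first by random sampling with deletion~\cite{Cil10} and later by a greedy algorithm~\cite{Cil17}. We know of no larger exponent for any $g\ge3$. All of these constructions need $g$ of order $1/\eps$, whereas the conjecture predicts that $g$ need not grow at all. This leaves the following problem.

\begin{question}\label{q:main}
Can the Erd\H{o}s--R\'enyi trade-off be beaten by more than a constant factor? That is, are there $B_2[g]$ sequences with $A(X)\ge X^{1/2-\eps}$ for all large $X$ and $g=o(1/\eps)$?
\end{question}

We show that $g$ can be made smaller than every fixed power of $1/\eps$.

\begin{theorem}[Main Theorem]\label{thm:main}
There is an absolute constant $c>0$ such that, for every sufficiently large $g$, there is a $B_2[g]$ sequence $A$ with
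\[
A(X)\ge X^{1/2-\eps}\quad\text{for all large }X,\qquad\text{where }\eps=g^{-c\log\log g}.
\]
For fixed $g$, a deterministic algorithm decides whether $n\in A$ in time polynomial in $\log n$.
\end{theorem}

Table~\ref{tab:compare} compares this bound with earlier ones. The theorem answers Question~\ref{q:main}, but it does not prove Erd\H{o}s's conjecture. Our constants are also poor, so the improvement begins only at very large $g$.

\begin{table}[ht]
\centering\small
\begin{tabular}{|l|c|c|}
\hline
Construction & Range of $g$ & Exponent\\
\hline
Greedy algorithm & $g\ge1$ & $1/3$\\
Logarithms of primes \cite{Ruz98,Cil14} & $g\ge1$ & $\sqrt2-1$\\
Random sequences \cite{ER60} & $g\ge1$ & $1/2-1/(2g+2)$\\
Deletion, modified greedy algorithm \cite{Cil10,Cil17} & $g\ge1$ & $1/2-1/(4g+2)$\\
\hline
Multiscale composition (\textbf{Theorem~\ref{thm:main}}) & large $g$ & $1/2-g^{-c\log\log g}$\\
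\hline
Upper bound & $g\ge1$ & $1/2$\\
\hline
\end{tabular}
\caption{Density exponents of infinite $B_2[g]$ sequences, up to an arbitrarily small loss.}
\label{tab:compare}
\end{table}

\subsection{Our Results and Techniques}

We work with digit vectors over a prime field $\F_p$. The members of $A$ with $\ell$ digits will form the graph $\{(x,F_\ell(x))\}$ of a map $F_\ell\colon\F_p^\ell\to\F_p^\ell$. Vectors of different lengths are added after padding the shorter one with zeros at the high positions.

\begin{definition}[Sum evasive family]\label{def:evasive}
Let $\Lambda$ be an infinite set of positive integers. A family of maps $F_\ell\colon\F_p^\ell\to\F_p^\ell$, $\ell\in\Lambda$, is \emph{$g$-sum evasive} if, for all $\ell\ge\ell'$ in $\Lambda$ and all $\alpha,\beta\in\F_p^\ell$, at most $g$ pairs $(x,x')\in\F_p^\ell\times\F_p^{\ell'}$ satisfy
\begin{equation}\label{eq:system}
x+x'=\alpha,\qquad F_\ell(x)+F_{\ell'}(x')=\beta .
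\end{equation}
\end{definition}

Suppose that $p$ is large and that consecutive lengths in $\Lambda$ differ by a factor of at most $1+\eps$. Then such a family gives a $B_2[g]$ sequence with exponent $1/2-\eps$ (Theorem~\ref{thm:framework}).

\paragraph{Key Idea: Composition.}
Brakensiek, Chen, Cheraghchi, Goyal, Guruswami, Putterman and Zhang~\cite{BCC26} construct subspace evasive sets of the form
\[
\{(x,f(E_1x),\dots,f(E_mx))\},
\]
where the $E_i$ are linear maps and $f$ is a local gadget. On any subspace of low dimension, the gadget confines each $E_ix$ to a short list. A list-recovery property of the linear maps then bounds the number of possible $x$.

The same mechanism applies to sums. Cut $x$ into blocks, regard each block as an element of a field, and take $f(z)=z^2$. If both summands are cut in the same way, then \eqref{eq:system} confines each block of $x$ to a list of size two.

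This alone does not beat random sequences. A single partition that serves all the lengths in $\Lambda$ has at least about $1/\eps$ blocks, so the product of the lists is exponentially large. One could restrict $x$ to a list-recoverable code of rate $1-\eps$. But even the list size of a random code is of order $1/\eps$, which only recovers the Erd\H{o}s--R\'enyi bound.

We use far fewer blocks. Their sizes decrease geometrically with a large ratio $\lambda$, so there are about $\log_\lambda(1/\eps)$ of them. The product of the lists then has size about $(1/\eps)^{1/\log_2\lambda}$. In exchange, the partition has to change with the length, and we must handle sums of vectors that are cut differently.

\paragraph{The Building Blocks.}
The first ingredient is a family of partitions in which cuts at different scales move at different times. Any two of these partitions agree except in two windows and in a top segment occupied only by the longer vector. In each window, \eqref{eq:system} yields quadratic equations in $O(\lambda^5)$ unknowns over a large field.

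The second ingredient makes the number of solutions finite for every right-hand side. In the lower window, it is enough to multiply the gadgets by suitable scalars. In the upper window we lose two equations, because the shorter vector ends in blocks that are too small to be described over the large field. We replace them by two linear equations. These are added to a block of the longer vector that the shorter one does not reach. They play the role of the rank condenser in~\cite{BCC26}, since they cut a low-dimensional set of candidates down to a finite one.

B\'ezout's theorem now bounds the cost of both windows by $2^{O(\lambda^5)}$. This cost is paid only once, however many scales there are. Hence
\[
\log_2 g\le\log_\lambda(1/\eps)+O(\lambda^5),
\]
and we take $\lambda$ to be a small power of $\log(1/\eps)$.

\subsection{Related Work}

\paragraph{Digit Constructions.}
The parabola was used as a Sidon set by Erd\H{o}s and Tur\'an~\cite{ET41}. Ruzsa~\cite{Ruz98} and Cilleruelo~\cite{Cil14} build infinite Sidon sequences from digit strings that add without carries and reveal the lengths of the summands. Our passage from vectors to integers follows this practice. Jain, Pham, Sawhney and Zakharov~\cite{JPSZ24} place a finite algebraic gadget in each digit to obtain an explicit economical additive basis. We use their notion of explicitness.

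\paragraph{Evasion via B\'ezout's Theorem.}
Proving that a system has finitely many solutions and then bounding them by its degree is the method behind norm graphs~\cite{KRS96} and the evasive sets of Dvir and Lovett~\cite{DL12} and Dvir, Koll\'ar and Lovett~\cite{DKL14}. Generic coefficients are used for a similar purpose in Bukh's random algebraic constructions~\cite{Buk15}. Linear sections that evade varieties are studied by Guo~\cite{Guo24}.

\paragraph{Delayed Merging.}
Blocks of geometrically varying sizes whose merges are delayed also occur in dynamic data structures~\cite{BS80,OvL81}. Our partitions are in the same spirit.

\subsubsection{Paper Structure}
Section~\ref{sec:framework} turns sum evasive families into $B_2[g]$ sequences. Section~\ref{sec:blocks} provides the partitions and the algebraic tools. Section~\ref{sec:construction} combines them to prove the density bound, and Section~\ref{sec:algorithm} gives the membership algorithm.

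\paragraph{Notation.}
We write $(a,b]$ for the set of integers $t$ with $a<t\le b$. The restriction of a vector $x$ to a set $I$ of positions is $x_I$. The algebraic closure of a field $K$ is $\overline K$. A \emph{form} is a homogeneous polynomial, and a zero of a system of forms is \emph{trivial} if it is the origin.

\section{From Sum Evasive Families to Integer Sequences}\label{sec:framework}

\begin{theorem}\label{thm:framework}
Let $(F_\ell)_{\ell\in\Lambda}$ be a $g$-sum evasive family over $\F_p$, and let $0<\delta<1$. Suppose that the successor of each $\ell$ in $\Lambda$ is at most $(1+\delta)\ell$. Then there is a $B_2[g]$ sequence $A$ such that, for all large $X$,
\[
A(X)\ge X^{\frac12-\frac\delta2-\frac{\log12}{4\log p}}.
\]
\end{theorem}

\begin{proof}
Identify $\F_p$ with $\{0,\dots,p-1\}$ and put $Q=12p^2$. For $\ell\in\Lambda$, $x\in\F_p^\ell$ and $y=F_\ell(x)$, define
\begin{equation}\label{eq:digits}
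a(\ell,x)=\sum_{t=1}^{\ell}\bigl(x_t+2p\,y_t+4p^2\bigr)Q^{t-1}.
\end{equation}
These integers are distinct. Let $A$ be the set of all of them.

Consider a sum $n=a(\ell,x)+a(\ell',x')$ with $\ell\ge\ell'$, and write $y'=F_{\ell'}(x')$. At every position,
\[
x_t+x'_t<2p\qquad\text{and}\qquad(x_t+x'_t)+2p(y_t+y'_t)<4p^2 .
\]
So there are no carries in base $Q$. The $t$-th digit of $n$ determines $x_t+x'_t$, $y_t+y'_t$, and the number of summands of length at least $t$. Thus $n$ determines $\ell$, $\ell'$ and both right-hand sides in \eqref{eq:system}. It follows that $n$ has at most $g$ representations.

Given a large $X$, let $\ell\in\Lambda$ be maximal with $Q^\ell\le X$. Then $A(X)\ge p^\ell$ and $X<Q^{(1+\delta)\ell}$. Therefore
\[
\frac{\log A(X)}{\log X}\ge\frac{1}{1+\delta}\cdot\frac{1}{2+\log12/\log p}\ge\frac12-\frac\delta2-\frac{\log12}{4\log p}.\qedhere
\]
\end{proof}

\section{Building Blocks}\label{sec:blocks}

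From now on, fix an even integer $\lambda\ge8$ and an integer $s\ge1$.

\subsection{Staggered Partitions}

For integers $t\ge1$ and $i\ge0$, let $c_i(t)$ be the largest positive multiple of $\lambda^i$ that is at most $t-\lambda^i/2$. If there is none, put $c_i(t)=0$. The offset $\lambda^i/2$ is what separates the times at which different cuts move.

\begin{lemma}\label{lem:cuts}
The cuts have the following properties.
\begin{enumerate}
\item[(a)] $t-c_i(t)<\frac32\lambda^i$. If $c_i(t)>0$, then also $t-c_i(t)\ge\frac12\lambda^i$.
\item[(b)] $c_{i+1}(t)\le c_i(t)$.
\item[(c)] If $0<t-t'\le\lambda^r/2$, then $c_i(t)\ne c_i(t')$ for at most one $i\ge r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate from the definition. For (b), if $c_{i+1}(t)$ is positive, then it is a positive multiple of $\lambda^i$ that is at most $t-\lambda^i/2$.

For (c), suppose that $c_i(t)\ne c_i(t')$. Then $c_i(t)>c_i(t')$, so the number $\tau_i=c_i(t)+\lambda^i/2$ satisfies $t'<\tau_i\le t$. Suppose that this happens for two indices $i>i'\ge r$. Since $\lambda$ is even, $\tau_i$ is a multiple of $\lambda^{i'}$. On the other hand, $\tau_{i'}$ is an odd multiple of $\lambda^{i'}/2$. Hence $|\tau_i-\tau_{i'}|\ge\lambda^{r}/2\ge t-t'$, a contradiction.
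\end{proof}

\begin{definition}[Levels, cells and blocks]
A \emph{level of order $k$}, where $k\ge s+3$, is a multiple $T$ of $\lambda^{k-s}$ with $\lambda^k\le T<\lambda^{k+1}$. Its \emph{length} is
\[
\ell(T)=c_{k-s-3}(T)=T-\lambda^{k-s-3}.
\]
An \emph{$i$-cell} is an interval $(r\lambda^i,(r+1)\lambda^i]$ with $r\ge0$ an integer. For $k-s-3\le i\le k$, the interval $(c_{i+1}(T),c_i(T)]$, if nonempty, is the \emph{block of $T$ of scale $i$}. Two blocks are regarded as equal when they have the same interval and the same scale.
\end{definition}

A block of scale $i$ is a union of $i$-cells. Since $c_{k+1}(T)=0$, the blocks of $T$ partition $(0,\ell(T)]$. There are at most $s+4$ of them. The next lemma compares the partitions of two levels.

\begin{lemma}\label{lem:compare}
Let $T>T'$ be levels, with $T$ of order $k$. Define $j$ by $\lambda^{j+2}\le T-T'<\lambda^{j+3}$.
\begin{enumerate}
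\item[(a)] $k-s-3\le j\le k-2$.
\item[(b)] Let $J$ be the least index $J\ge j+4$ with $c_J(T)=c_J(T')$. Then $J\le j+5$, and $c_i(T)\ne c_i(T')$ for at most one $i>J$.
\item[(c)] $c_j(T')\le\ell(T')\le c_j(T')+2\lambda^j\le c_{j+1}(T)$.
\item[(d)] $T$ has a block of scale $j$, and this block contains at least two $j$-cells.
\end{enumerate}
In particular, $\ell(T')<\ell(T)$.
\end{lemma}

\begin{proof}
If $T'\ge\lambda^{k-1}$, then $T$ and $T'$ are both multiples of $\lambda^{k-s-1}$. Otherwise $T-T'>\lambda^k-\lambda^{k-1}$. In either case $\lambda^{k-s-1}\le T-T'<\lambda^{k+1}$, which gives (a). Part (b) follows from Lemma~\ref{lem:cuts}(c) with $r=j+4$.

The order of $T'$ is at most $k$, so (a) and Lemma~\ref{lem:cuts}(b) give the first inequality in (c). The second holds because $\ell(T')\le T'<c_j(T')+\frac32\lambda^j$. For the third,
\[
c_{j+1}(T)>T-\tfrac32\lambda^{j+1}\ge T'+\lambda^{j+2}-\tfrac32\lambda^{j+1}\ge c_j(T')+2\lambda^j .
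\]
In particular $c_{j+1}(T)>0$. Lemma~\ref{lem:cuts}(a) now gives
\[
c_j(T)-c_{j+1}(T)>\bigl(\tfrac\lambda2-\tfrac32\bigr)\lambda^j\ge2\lambda^j,
\]
which proves (d). Finally, $\ell(T')\le c_{j+1}(T)<c_j(T)\le\ell(T)$.
\end{proof}

\subsection{Local Gadgets}\label{sec:gadgets}

Let $p$ be an odd prime and let $K_0=\F_p$. For each $i\ge0$, fix an extension $K_{i+1}/K_i$ of degree $\lambda$ together with a basis. These bases identify the $\F_p$-vectors on an $i$-cell with the elements of $K_i$.

For each block $B$ of scale $i$ consisting of $d$ cells of that scale, fix an extension $K_B/K_i$ of degree $d$ together with a basis. This identifies the vectors on $B$ with the elements of $K_B$. We write $x_B^2$ for the square in this field, read again as a vector on $B$.

For every $j\le i$, the $j$-cells of $B$ give $K_j$-linear coordinates on $K_B$. In these coordinates, squaring is a tuple of quadratic forms over $K_j$, one for each $j$-cell.

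\begin{lemma}\label{lem:square}
These quadratic forms have only the trivial common zero over $\overline{K_j}$.
\end{lemma}

\begin{proof}
Over $\overline{K_j}$, they describe squaring in the algebra $K_B\otimes_{K_j}\overline{K_j}$. Extensions of finite fields are separable, so this algebra is a product of copies of $\overline{K_j}$. It has no nonzero element whose square is zero.
\end{proof}

\subsection{Resultants and Linear Sections}

We use the following standard facts; see \cite[Chapter~3]{CLO05}, and \cite{Jou91} for resultants over arbitrary rings.

\begin{fact}\label{fact:res}
Fix positive integers $d_1,\dots,d_m$. There is a polynomial $\Res$ with integer coefficients, in the coefficients of forms $f_1,\dots,f_m$ of these degrees in $m$ variables, such that the following hold over every field $K$.
\begin{enumerate}
\item[(a)] $\Res(f_1,\dots,f_m)\ne0$ if and only if the forms have only the trivial common zero over $\overline K$.
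\item[(b)] (B\'ezout.) Suppose that $\Res(f_1,\dots,f_m)\ne0$, and let $r_1,\dots,r_m$ be polynomials with $\deg r_t<d_t$. Then the system $f_1+r_1=\dots=f_m+r_m=0$ has at most $d_1\cdots d_m$ solutions in $K^m$.
\end{enumerate}
\end{fact}

\begin{lemma}\label{lem:section}
Let $f_1,\dots,f_m$ be forms of positive degree in $m\ge2$ variables over an algebraically closed field, with only the trivial common zero. Any two of them can be replaced by suitable linear forms so that the new system again has only the trivial common zero.
\end{lemma}

\begin{proof}
Let $V\subseteq\mathbb P^{m-1}$ be the zero set of the other $m-2$ forms. By the projective dimension theorem, a component of $V$ of dimension at least two would contain a common zero of the two deleted forms. Hence $\dim V\le1$. Choose a hyperplane that contains no component of $V$. It meets $V$ in a finite set. Then choose a second hyperplane that misses this set. Both choices are possible because the field is infinite.
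\end{proof}

\section{Dense $B_2[g]$ Sequences}\label{sec:construction}

\subsection{The Construction}

Let $B=(a,b]$ be a block of scale $i$. We attach to it a scalar $\gamma_B\in\F_p$ and a matrix $L_B$ over $\F_p$. The rows of $L_B$ are indexed by the $i$-cells of $B$, and its columns by the $i$-cells of $(0,a]$. Thus $L_B$ maps vectors on $(0,a]$ to vectors on $B$. This map is $K_j$-linear for every $j\le i$, and it is zero if $a=0$. We call the scalars $\gamma_B$ and the entries of the matrices $L_B$ the \emph{parameters}. They depend only on the block, and not on the level in which it is used.

For a level $T$, define $F_T\colon\F_p^{\ell(T)}\to\F_p^{\ell(T)}$ on each block $B=(a,b]$ of $T$ by
\begin{equation}\label{eq:construction}
F_T(x)_B=\gamma_B\,x_B^2+L_B\,x_{(0,a]} .
\end{equation}
Distinct levels have distinct lengths by Lemma~\ref{lem:compare}, so we may index the family by levels.

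\begin{theorem}\label{thm:evasive}
There is $p_0=p_0(\lambda,s)$ such that, for every prime $p\ge p_0$, the parameters can be chosen so that the family $(F_T)$ is $2^{s+4+2\lambda^5}$-sum evasive.
\end{theorem}

\subsection{Choosing the Parameters}\label{sec:parameters}

Fix levels $T>T'$, and let $j$ and $J$ be as in Lemma~\ref{lem:compare}. We write $c_i$ for $c_i(T)$ whenever it equals $c_i(T')$. We associate one or two \emph{windows} with this pair. Each consists of an interval $R$, a scale, a set $\cB$ of blocks of $T$, and a set $\cB'$ of blocks of $T'$.

\begin{itemize}
\item The \emph{upper window} has $R=(c_J,c_{j+1}(T)]$ and scale $j$. The set $\cB$ consists of the blocks of $T$ of scales $j+1,\dots,J-1$, which partition $R$. The set $\cB'$ consists of the blocks of $T'$ of scales $j,\dots,J-1$, which partition $(c_J,c_j(T')]\subseteq R$.
\item The \emph{lower window} exists if $c_i(T)\ne c_i(T')$ for some $i>J$. This $i$ is unique. The window has $R=(c_{i+1},c_{i-1}]$ and scale $i-1$. The sets $\cB$ and $\cB'$ consist of the blocks of scales $i-1$ and $i$ of $T$ and of $T'$, respectively. Each of them partitions $R$.
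\end{itemize}

Let $e$ be the scale of a window, and let $m$ be the number of $e$-cells in $R$. By Lemma~\ref{lem:cuts}(a),
\begin{equation}\label{eq:sizes}
m<\tfrac32\lambda^5\ \text{ for the upper window},\qquad m<\tfrac32\lambda^2\ \text{ for the lower window}.
\end{equation}
For a vector $\xi\in K_e^m$ on $R$, put
\[
\Phi(\xi)=\sum_{B\in\cB}\gamma_B\,\xi_B^2+\sum_{B\in\cB'}\gamma_B\,\xi_B^2 ,
\]
where each term is extended by zero outside its block. This is a tuple of $m$ quadratic forms over $K_e$, indexed by the $e$-cells of $R$.

We now define the \emph{leading system} of the window. For the lower window it is $\Phi$. For the upper window, let
\[
Z=(c_j(T'),\,c_j(T')+2\lambda^j].
\]
By Lemma~\ref{lem:compare}(c), $Z$ consists of two $j$-cells of $R$. Let $B_0$ be the block of $T$ of scale $j$, which lies immediately above $R$. The leading system consists of the $m-2$ forms of $\Phi$ indexed by the cells outside $Z$, together with two linear forms. These are the first two rows of $L_{B_0}$, restricted to the columns in $R$. The two rows exist by Lemma~\ref{lem:compare}(d).

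In both cases we have $m$ forms in $m$ variables, and their coefficients are linear in the parameters. Treating the parameters as indeterminates, we obtain the resultant of the leading system as a polynomial over $K_e$. We call it the \emph{window polynomial}.

\begin{lemma}\label{lem:nonzero}
Every window polynomial is nonzero.
\end{lemma}

\begin{proof}
It suffices to find values of the parameters in $\overline{K_e}$ at which the polynomial does not vanish. Put $\gamma_B=1$ for $B\in\cB$ and $\gamma_B=0$ for $B\in\cB'\setminus\cB$. On each $B\in\cB$, the tuple $\Phi(\xi)$ is then either $\xi_B^2$ or $2\xi_B^2$. These blocks partition $R$, and $p$ is odd. By Lemma~\ref{lem:square}, $\Phi$ has only the trivial zero over $\overline{K_e}$. Together with Fact~\ref{fact:res}(a), this settles the lower window.

For the upper window, use Lemma~\ref{lem:section} to replace the two forms indexed by $Z$ with linear forms. Assign the coefficients of these linear forms to the corresponding entries of $L_{B_0}$, and apply Fact~\ref{fact:res}(a) again.
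\end{proof}

\begin{lemma}\label{lem:choice}
If $p\ge p_0(\lambda,s)$, the parameters can be given nonzero values in $\F_p$ at which no window polynomial vanishes.
\end{lemma}

\begin{proof}
Consider the pairs $T>T'$ in which $T$ has a given order $k$. Their window polynomials are determined by $T$, by $j$, and by the numbers $c_i(T')$ with $k-s-3\le i\le k$. There are fewer than $\lambda^{s+1}$ choices for $T$, and at most $s+2$ choices for $j$. Each of the numbers $c_i(T')$ is a multiple of $\lambda^{k-s-3}$ below $\lambda^{k+1}$, so it takes at most $\lambda^{s+4}$ values. Thus order $k$ contributes at most $M$ distinct polynomials, where $M$ depends only on $\lambda$ and $s$.

These polynomials involve only blocks whose scales lie between $k-s-3$ and $k$. Hence each parameter occurs in at most $(s+4)M$ window polynomials. By \eqref{eq:sizes}, their degrees are at most some $D$ that depends only on $\lambda$.

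There are finitely many blocks of each scale. List the parameters in order of increasing scale, and fix them one at a time. We maintain the invariant that every window polynomial is a nonzero polynomial in the parameters not yet fixed. It holds at the start by Lemma~\ref{lem:nonzero}. A nonzero polynomial of degree at most $D$ becomes identically zero for at most $D$ values of a given variable. So a nonzero value that preserves the invariant exists whenever $p-1>(s+4)MD$. Each window polynomial involves finitely many parameters, and it therefore ends as a nonzero constant.
\end{proof}

\subsection{Counting Representations}

\begin{proof}[Proof of Theorem~\ref{thm:evasive}]
Choose the parameters by Lemma~\ref{lem:choice}. Fix levels $T\ge T'$ and vectors $\alpha,\beta$, and consider the solutions of
\[
x+x'=\alpha,\qquad F_T(x)+F_{T'}(x')=\beta .
\]
Since $x$ determines $x'$, it suffices to count the possible $x$. We determine $x$ from the low positions to the high ones.

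\smallskip\noindent\emph{Common blocks.}
Let $B=(a,b]$ be a block of both levels. By \eqref{eq:construction},
\[
\gamma_B\bigl(x_B^2+(\alpha_B-x_B)^2\bigr)=\beta_B-L_B\,\alpha_{(0,a]} .
\]
This is a quadratic equation for $x_B$ in the field $K_B$, with leading coefficient $2\gamma_B\ne0$. So $x_B$ has at most two possible values.

If $T=T'$, every block is common, and there are at most $2^{s+4}$ solutions. Assume from now on that $T>T'$, and use the notation of Section~\ref{sec:parameters}. By Lemma~\ref{lem:compare}(b), the interval $(0,c_J]$ is partitioned into common blocks and the lower window, if there is one. The upper window comes next. It is followed by the positions above $c_{j+1}(T)$.

\smallskip\noindent\emph{The lower window.}
Fix $x$ at all positions below its interval $R$, and put $\xi=x_R$. Substitute $x'=\alpha-x$ into the second equation and restrict it to $R$. The terms that involve the matrices $L_B$ are affine functions of $\xi$ over $K_e$. Each square $(\alpha_B-\xi_B)^2$ is $\xi_B^2$ plus an affine function. The equations therefore take the form
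\[
\Phi(\xi)+(\text{terms of degree at most one})=0 .
\]
The window polynomial does not vanish at our parameters. By Fact~\ref{fact:res}(b) and \eqref{eq:sizes}, there are at most $2^{3\lambda^2/2}$ possible values of $\xi$.

\smallskip\noindent\emph{The upper window.}
Fix $x$ on $(0,c_J]$, and put $\xi=x_R$ for the interval $R$ of the upper window. Consider the second equation on a $j$-cell $C\subseteq R\setminus Z$.

If $C$ lies below $Z$, then it is contained in one block of $\cB$ and one block of $\cB'$. If $C$ lies above $Z$, then it is contained in one block of $\cB$ and in no block of $\cB'$. In the latter case $F_{T'}(x')$ is zero on $C$, by Lemma~\ref{lem:compare}(c). In both cases, the substitution $x'=\alpha-x$ gives
\[
\Phi(\xi)_C+(\text{terms of degree at most one})=0 .
\]
This provides $m-2$ equations over $K_j$.

By Lemma~\ref{lem:compare}(c), the block $B_0$ lies entirely above $\ell(T')$. Hence $x_{B_0}=\alpha_{B_0}$, and
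\[
L_{B_0}\,x_{(0,c_{j+1}(T)]}=\beta_{B_0}-\gamma_{B_0}\alpha_{B_0}^2 .
\]
The first two rows are affine equations for $\xi$. Their linear parts are the two linear forms of the leading system. Altogether, $\xi$ satisfies $m$ equations obtained from the leading system by adding terms of lower degree. By Fact~\ref{fact:res}(b) and \eqref{eq:sizes}, there are at most $2^{3\lambda^5/2}$ possible values of $\xi$.

\smallskip\noindent\emph{The remaining positions.}
Above $c_{j+1}(T)$ the vector $x'$ is zero, so $x$ equals $\alpha$ there.

\smallskip
There are at most $s+4$ common blocks. The number of solutions is therefore at most
\[
2^{s+4}\cdot2^{3\lambda^2/2}\cdot2^{3\lambda^5/2}\le2^{s+4+2\lambda^5}.\qedhere
\]
\end{proof}

Combining Theorems~\ref{thm:framework} and~\ref{thm:evasive} gives the following trade-off.

\begin{theorem}\label{thm:tradeoff}
For every even $\lambda\ge8$ and every $s\ge1$, there is a $B_2[2^{s+4+2\lambda^5}]$ sequence $A$ with $A(X)\ge X^{1/2-2\lambda^{-s}}$ for all large $X$.
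\end{theorem}

\begin{proof}
The level that follows a level $T$ of order $k$ is $T^+=T+\lambda^{k-s}$. Hence
\[
\frac{\ell(T^+)}{\ell(T)}\le\frac{1+\lambda^{-s}}{1-\lambda^{-s-3}}\le1+2\lambda^{-s}.
\]
Take a prime $p\ge\max\{p_0(\lambda,s),12^{\lambda^s}\}$. Apply Theorem~\ref{thm:framework}, with $\delta=2\lambda^{-s}$, to the family from Theorem~\ref{thm:evasive}. The resulting exponent is at least $\frac12-\lambda^{-s}-\frac14\lambda^{-s}$.
\end{proof}

\section{Algorithmic Membership}\label{sec:algorithm}

We finally check that every choice above can be made efficiently. In this section $\lambda$, $s$ and $p$ are constants.

\begin{theorem}\label{thm:algorithm}
The sequence in Theorem~\ref{thm:tradeoff} can be chosen so that a deterministic algorithm decides whether $n\in A$ in time polynomial in $\log n$.
\end{theorem}

\begin{proof}
Expand $n$ in base $12p^2$. Reject unless the digits have the form in \eqref{eq:digits} and their number is $\ell(T)$ for some level $T$. Otherwise, read off $x$ and $y$. It remains to test whether $y=F_T(x)$.

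Let $k$ be the order of $T$, so that $\lambda^k=O(\log n)$. We need the parameters of scale at most $k$. We compute them by running the procedure of Lemma~\ref{lem:choice} in a fixed order, always taking the least admissible value. There are $O(k)$ such parameters, and they occur only in window polynomials that arise from levels $T$ of order at most $k+s+3$.

All the fields involved have degree $O(\log n)$ over $\F_p$. In fixed characteristic, an irreducible polynomial of a given degree over a given finite field can be found in deterministic polynomial time~\cite{Sho90}. We use this algorithm, with power bases, to define the extensions in Section~\ref{sec:gadgets}.

Each window polynomial is obtained by substituting linear forms in boundedly many parameters into one of finitely many fixed integer polynomials. It can therefore be expanded, specialized and tested for being zero with a bounded number of field operations. So the parameters, and then $F_T(x)$, can be computed in time polynomial in $\log n$.
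\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For large $g$, let $s=\lfloor\frac12\log_2g\rfloor$, and let $\lambda$ be the largest even integer with $4+2\lambda^5\le\frac12\log_2g$. Then $\lambda\ge8$ and $2^{s+4+2\lambda^5}\le g$. Since $\lambda=\Theta((\log g)^{1/5})$, we have $2\lambda^{-s}\le g^{-c\log\log g}$ for an absolute constant $c>0$. Apply Theorems~\ref{thm:tradeoff} and~\ref{thm:algorithm}.
\end{proof}

\section*{AI Methodology}
The results and the text of this paper were produced by an AI system. The proofs have not been independently refereed.

\end{document}
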